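\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\hoe}{\mathsf{hoe}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\hoCom}{\mathsf{hoCom}}
\newcommand{\FM}{\mathsf{FM}}
\newcommand{\op}{\mathcal}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Relative formality of the little cubes operads\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, over every field, the exact range of arities in which the map $E_n\to E_{n+k}$ is formal. We also show that in characteristic $p$ non-formality persists when the symmetric group actions are forgotten: no $E_n$ with $n\geq 2$ is formal as a shuffle operad, and $E_2$ is formal as a planar operad exactly up to arity $p+1$.
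\end{abstract}

\maketitle

\section{Introduction}
Let $\K$ be a field of characteristic $p$, with the convention $p=\infty$ in characteristic zero. Write $E_n$ for the operad of $\K$-chains on the little $n$-cubes, without operations of arity zero, and $\e_n$ for its homology. This paper is about the standard maps
\[
\iota\colon E_n\to E_{n+k},\qquad n,k\geq 1.
\]
An operad map is \emph{formal} if a zigzag of commutative squares, whose vertical arrows are quasi-isomorphisms, connects it to the map it induces on homology. An operad or a map is \emph{formal in arities $\leq r$} if it becomes formal after dividing out all operations of arity $>r$.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $n,k\geq 1$ and $r\geq 2$ be integers. The map $E_n\to E_{n+k}$ is formal over $\K$ in arities $\leq r$ if and only if
\[
r<p\quad\text{for } k\geq 2,\qquad\qquad r<\min(p,4)\quad\text{for } k=1.
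\]
\end{thm}

Over $\R$, Turchin and Willwacher \cite{TW} proved that $\iota$ is formal for $k\geq2$ and not formal for $k=1$, extending work of Kontsevich \cite{K} and Lambrechts and Voli\'c \cite{LV}. The formality statement was later established over $\Q$ \cite{FW}, and equivariantly \cite{BCH}.

In positive characteristic the closest result is due to Boavida de Brito and Horel. They prove that $E_n$ is formal in arities $<p$, and that for $k\geq 2$ the map $\iota$ is formal in homological degrees $\leq \gcd(n-1,k)(p-2)$ \cite[Corollary A, Theorem B]{BH}. In terms of arities the latter gives the range
\[
(r-1)(n+k-1)\leq \gcd(n-1,k)(p-2).
\]
This is optimal for $n=1$, but for $n\geq2$ it never goes beyond $r=p/2$. The necessity of $r<p$ is also known \cite{CH,BH}. Theorem \ref{thm:main} closes the gap for $k\geq 2$, and for $k=1$ it locates the first obstruction over every field.

The proof uses neither graph complexes nor configuration space integrals. For $k\geq 2$ we deduce relative formality from absolute formality: a map $\Com\to E_k$ in the homotopy category forces $\iota$ to factor through $\Com$. For $k=1$ we compute an obstruction in arity four by elementary geometry. Its value is $\pm\frac1{12}$.

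The obstruction in arity $p$ comes from the action of the symmetric group $\bbS_p$, so one may hope to remove it by forgetting that action. One can either keep all compositions, which gives a shuffle operad \cite{DK}, or keep only those that respect the order of the inputs, which gives a planar operad. Formality implies shuffle formality, which implies planar formality.

\begin{thm}\label{thm:shuffle}
Let $p<\infty$ and $n\geq 2$. As a shuffle operad, $E_n$ is formal in arities $\leq (n-1)(p-1)+2$, and is not formal in arities $\leq n(p-1)+2$. In particular, none of the maps $\iota$ is formal as a map of shuffle operads.
\end{thm}

\begin{thm}\label{thm:planar}
Let $p<\infty$. As a planar operad, $E_2$ is formal in arities $\leq r$ if and only if $r\leq p+1$.
\end{thm}

The question of planar formality in positive characteristic was raised in \cite{LV}. Salvatore \cite{Sal} proved the non-formality of $E_2$ for $p=2$ and asked what happens at odd primes; the question is repeated in \cite{BH}. Theorem \ref{thm:planar} answers it. Earlier results at odd primes concern the map $E_1\to E_2$, whose non-formality is a weaker statement. Moriya \cite{Mor} treated $p=3$, and Salvatore observed (see \cite{MS}) that a theorem of Goodwillie \cite{Goo} prevents the collapse of the associated Sinha spectral sequence.

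The two bounds in Theorem \ref{thm:shuffle} determine the exact range for $p=2$, and Theorem \ref{thm:planar} determines it for $n=2$. We do not determine it in the other cases, nor do we decide planar formality for $n\geq3$.

\section{Notation and prerequisites}\label{sec:notation}
Differentials have degree $-1$ and are denoted by $\partial$. Operads are reduced: $\op P(0)=0$ and $\op P(1)=\K$. This is no restriction on the zigzags above, since replacing the arity one part by the span of the unit is functorial. Once $r$ is fixed, all operads are tacitly truncated at arity $r$.

For $n\geq2$ the operad $\e_n$ is generated by a commutative product $\wedge$ and a bracket of degree $n-1$. The number of brackets is called the \emph{weight}, and the weight zero part is $\Com$. The operad $\e_1$ is the associative operad. The map $H(\iota)$ always factors through $\Com$. We write $\epsilon\colon E_n\to\Com$ for the augmentation.

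The operad $\e_n$ is Koszul over any field, see \cite{Fr}. Let $\hoe_n\to \e_n$ be its Koszul resolution. The generators of arity $j$ have degrees
\begin{equation}\label{equ:degrees}
j-2+w(n-1),\qquad 0\leq w\leq j-1.
\end{equation}
For $n\geq2$ the differential preserves the weight $w$, and the weight zero suboperad is the Koszul resolution $\hoCom$ of $\Com$. Since $\e_n$ is generated in arity two, a map $\hoe_n\to E_n$ is a quasi-isomorphism as soon as it is one in arity two.

If $m$ is an associative binary operation in an operad, the Hochschild differential of an element $x$ of arity $j$ is
\[
\delta x=m\circ_2x+\sum_{i=1}^j(-1)^i\,x\circ_i m+(-1)^{j+1}m\circ_1x.
\]

\subsection{Homotopies}
We use the standard homotopy theory of operads (cf.\ \cite{Hin}) for shuffle operads, for planar operads, and for symmetric operads truncated at an arity $r<p$. In these settings every operad is fibrant, and quasi-free operads with decomposable differential are cofibrant. A homotopy defined on the generators of arity $\leq j$ extends to the whole operad, with one end prescribed.

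In the symmetric setting a path object for $\op Q$ is given by $\op Q^I(j)=\Omega_j\otimes\op Q(j)$. Here $\Omega_j\subset \K[t,dt]$ is spanned by $1$ and by $t^a$, $t^{a-1}dt$ for $1\leq a<j$. Since $j<p$, the Poincar\'e lemma holds in $\Omega_j$, and $\int_0^1$ is defined. A homotopy $F\colon\op P\to\op Q^I$ maps to both of its ends by evaluation, so formality of a map depends only on its homotopy class.

\subsection{Chain models}
As in \cite{LV,TW}, we may take $E_n=C(\FM_n)$, where $\FM_n$ is the Fulton--MacPherson operad and $C$ denotes semi-algebraic chains \cite{HLTV} tensored with $\K$. A semi-algebraic set has no nonzero chains above its dimension. The cross product $C(X)\otimes C(Y)\to C(X\times Y)$ is injective, because any finite set of chains is simplicial for a suitable triangulation. We denote by $\pi_{ab}$ the map to $\FM_n(2)=S^{n-1}$ that records the direction from the point $b$ to the point $a$.

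\section{Review of absolute formality}
We use the following results.

\begin{thm*}[\cite{FW}, {\cite[Corollary A, Theorem E]{BH}}]\leavevmode
\begin{enumerate}
\item[(A)] For $n\geq1$ and $r<p$, the operad $E_n$ is formal over $\K$ in arities $\leq r$.
\item[(B)] For $n\geq2$, $\K=\F_p$ and $u\in\F_p^\times$, there is an automorphism of $E_n$ in the homotopy category of dg operads which acts on the weight $w$ part of $\e_n$ by $u^w$.
\end{enumerate}
\end{thm*}

Statement (A) is proved over the prime field and extends by base change. Its sharpness comes from a Borsuk--Ulam argument of the kind given by Dold \cite{Dold}. We will need it in the following form.

\begin{lemma}\label{lem:dold}
Let $p<\infty$ and $n\geq2$, and let $G\subset\bbS_p$ be cyclic of order $p$. Let $A$ be a complex of $\K[G]$-modules with $H_i(A)=0$ for all nonzero $i\leq(n-1)(p-1)$. Then no equivariant chain map $A\to E_n(p)$ is an isomorphism on $H_0$.
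\end{lemma}
\begin{proof}
Suppose there is one, and put $h=(n-1)(p-1)+1$. The cone of $A\to E_n(p)\xrightarrow{\epsilon}\K$ has no homology in degrees $\leq h$. Hence the composite
\[
H_h(G;A)\to H_h(G;E_n(p))\to H_h(G;\K)=\K
\]
is onto. But the configuration space of $p$ points in $\R^n$ is equivariantly homotopy equivalent to a free $\bbS_p$-complex of dimension $h-1$ \cite{BZ}, so the middle group vanishes.
\end{proof}

Suppose that $\iota$ is formal in arities $\leq r$ with $r\geq p$. Then $E_{n+k}(p)$ is $G$-equivariantly quasi-isomorphic to its homology. A projective resolution $A$ of $H_0$ then contradicts Lemma \ref{lem:dold}. Thus $r<p$ is necessary in Theorem~\ref{thm:main}, and we assume it in the next two sections.

\section{Proof of Theorem \ref{thm:main} for $k\geq2$}\label{sec:k2}
Put $d=n+k$. We need three lemmas. The first two also hold for $k=1$.

\begin{lemma}\label{lem:criterion}
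Let $q\colon\hoe_d\to E_d$ be a quasi-isomorphism. If $\iota$ factors through $q|_{\hoCom}$ in the homotopy category, then $\iota$ is formal.
\end{lemma}
\begin{proof}
By (A) there is a quasi-isomorphism $q'\colon\hoe_n\to E_n$. By assumption $\iota q'$ is homotopic to $qf$ for some map $f\colon\hoe_n\to\hoCom\subset\hoe_d$. So it suffices to show that $f$ is formal. The composite of $f$ with $\hoe_d\to\e_d$ lands in degree zero. It therefore factors through $H_0(\hoe_n)$, and hence through $\hoe_n\to\e_n$. This gives a commutative square connecting $f$ to $H(f)$.
\end{proof}

Let $\iota'\colon E_k\to E_d$ be the inclusion along the last $k$ coordinates, and let $\otimes$ be the aritywise tensor product.

\begin{lemma}\label{lem:product}
The maps $\iota\circ(\id\otimes\epsilon)$ and $\iota'\circ(\epsilon\otimes\id)$ from $E_n\otimes E_k$ to $E_d$ agree in the homotopy category.
\end{lemma}
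\begin{proof}
Let $\op C_n$ be the little cubes operad, and let $\op O_n\supset\op C_n$ be the operad in which the cubes may overlap arbitrarily (compare \cite{Bud}). The spaces of $\op O_n$ are contractible. Multiplying the $i$-th cube of one configuration by the $i$-th cube of another defines operad maps
\[
\op C_n\times\op O_k\longrightarrow\op C_d\longleftarrow\op O_n\times\op C_k,
\]
which agree on $\op C_n\times\op C_k$. The projection $\op C_n\times\op O_k\to\op C_n$ is a weak equivalence. It has an operadic section, obtained by taking all cubes of the second factor to be the full cube, and on this section the left map is the standard inclusion. So in the homotopy category the left map is the projection followed by the standard inclusion. The same holds on the right. Now restrict to $\op C_n\times\op C_k$, take singular chains, and apply the Eilenberg--Zilber map.
\end{proof}

\begin{lemma}\label{lem:rigid}
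Let $d\geq3$. Every map $s\colon\hoCom\to E_d$ which is an isomorphism on $H_0$ is homotopic to the restriction of a quasi-isomorphism $\hoe_d\to E_d$.
\end{lemma}
\begin{proof}
By (A) there is a quasi-isomorphism $q\colon\hoe_d\to E_d$. After rescaling, $q$ and $s$ agree on $H_0$, which settles the case $r=2$. Let $r\geq3$. Under the equivalence $E_d\simeq\e_d$ given by $q$, the map $s$ becomes a map $\sigma\colon\hoCom\to\e_d$. This is a $C_\infty$-structure: a sequence of Harrison cochains $\sigma_j\in\e_d(j)$ of degree $j-2$ satisfying the $A_\infty$-relations, with $\sigma_2=\wedge$.

Suppose that $3\leq j<r$ and that $\sigma_i=0$ for $3\leq i<j$. The relation of arity $j+1$ says that $\delta\sigma_j=0$. If $\sigma_j\neq0$, its weight $w\geq 1$ satisfies
\[
j=w(d-1)+2>2w.
\]
After adjoining a unit for $\wedge$, the complex $(\e_d(\bullet),\delta)$ comes from a cosimplicial vector space. Its normalization is spanned by products of Lie words of length at least two, so in weight $w$ it vanishes in arities $>2w$. Hence $\sigma_j=\delta\nu$ for some $\nu\in\e_d(j-1)$. The first Eulerian idempotents project onto Harrison cochains and commute with $\delta$ \cite[\S\S4.5, 6.4]{Lod}. In arities $\leq j$ they are defined over $\Z[1/j!]$, so we may take $\nu$ to be a Harrison cochain. Replacing $\sigma_{j-1}$ by $\sigma_{j-1}\pm dt\,\nu$ and $\sigma_j$ by $(1-t)\sigma_j$ defines a homotopy in arities $\leq j$. Extending it, we achieve $\sigma_j=0$.

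By induction, $s$ and $q|_{\hoCom}$ are homotopic in arities $<r$. By homotopy extension we may assume that they agree there. Redefine $q$ to equal $s$ on the weight zero generators of arity $r$. These do not occur in any differential, so the result is an operad map. It extends $s$, and it is a quasi-isomorphism because arity two has not changed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $k\geq2$]
Since $k\geq2$, we have $\Com\subset\e_k$. So (A) provides a morphism $s\colon\Com\to E_k$ in the homotopy category, which we rescale so that $\epsilon s=\id$. Precomposing the identity of Lemma \ref{lem:product} with $\id\otimes s\colon E_n=E_n\otimes\Com\to E_n\otimes E_k$ gives
\begin{equation}\label{equ:factor}
\iota=\iota'\circ s\circ\epsilon.
\end{equation}
As $d\geq3$, Lemma \ref{lem:rigid} applies to $\iota's$, and Lemma \ref{lem:criterion} shows that $\iota$ is formal.
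\end{proof}

\section{Proof of Theorem \ref{thm:main} for $k=1$}

\subsection{Formality in arities at most three}
Let $r\leq3$ and $r<p$. The reflection $\rho$ in $\R^n\subset\R^{n+1}$ acts on $E_{n+1}$, and it acts on the homology of weight $w$ by $(-1)^w$. Choose a quasi-isomorphism $q\colon\hoe_{n+1}\to E_{n+1}$ sending weight $w$ into the $(-1)^w$-eigenspace. There is no obstruction to doing so, because the generators of arity three only impose the defining relations of $\e_{n+1}$.

The map $\iota$ lands in the invariant suboperad $E_{n+1}^\rho$. The cone of $q\colon\hoCom\to E_{n+1}^\rho$ has homology only in degree $2n$, whereas by \eqref{equ:degrees} the generators of $\hoe_n$ have degree at most $2n-1$. So every map $\hoe_n\to E^\rho_{n+1}$ lifts to $\hoCom$ up to homotopy. By Lemma \ref{lem:criterion}, $\iota$ is formal.

\subsection{An auxiliary operad}
It remains to show that $\iota$ is not formal when $r=4$ and $p\geq5$. Consider the following chains in $E_n$.
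\begin{itemize}
\item The half-sum $\wedge$ of two antipodal points of $\FM_n(2)$.
\item The fundamental chains $\lambda$ of $\FM_n(2)$ and $\mu$ of $\FM_n(3)$. They have degrees $n-1$ and $2n-1$, and every transposition acts on them by $(-1)^n$.
\item The fibers $\ell(a;c,d)$ and $g(a,b;c,d)$ over $\wedge$ of the maps $\pi_{cd}$ on $\FM_n(\{a,c,d\})$ and $\FM_n(\{a,b,c,d\})$. They are oriented by the positions of $a$ and $b$, and have degrees $n$ and $2n$.
\end{itemize}
In this section $a,b,c,d$ are labels of points. The chain $\partial\mu$ is a signed sum of three composites of $\lambda$ with itself, and $\partial\ell$ is a signed sum of three composites of $\lambda$ and $\wedge$. The chain $\partial g$ is a signed sum of ten terms, one for each set $A$ of colliding points:
\begin{equation}\label{equ:faces}
\begin{array}{l|l}
A&\text{term}\\\hline
\{c,d\}&\mu(a,b,c\wedge d)\\
\text{the five other pairs}&\ell\text{ with }\lambda\text{ inserted in one input}\\
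\{a,c,d\},\ \{b,c,d\}&\lambda(b,\ell(a;c,d)),\quad\lambda(a,\ell(b;c,d))\\
\{a,b,c\},\ \{a,b,d\}&\mu(a,b,c)\wedge d,\quad c\wedge\mu(a,b,d).
\end{array}
\end{equation}
Let $\op P$ be the quasi-free operad on five generators with these names, symmetries and boundaries. Its differential squares to zero, since the tree monomials in $\wedge$ and $\lambda$ are linearly independent in $E_n$. Let $f\colon\op P\to E_n\to E_{n+1}$ be the tautological map followed by $\iota$. Let $\kappa$ be the endomorphism of $\op P$ that fixes $\wedge$ and kills the other generators.

\emph{Assume that $\iota$ is formal.} Then $f$ factors through $\Com$ in the homotopy category. Any map $\op P\to\Com$ kills $\lambda,\mu,\ell,g$, by degree or, for $\lambda$ and $n=1$, by antisymmetry. Hence there is a homotopy $F\colon\op P\to E_{n+1}^I$ from $f\kappa$ to $f$. With $h=\int_0^1F$ we have
\begin{equation}\label{equ:homotopy}
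\partial h(x)+h(\partial x)=f(x)\qquad\text{for }x=\mu,\,g.
\end{equation}

Put $S=\FM_{n+1}(2)=S^n$, with antipodal map $\tau$. Let $D^\pm$ be the two hemispheres, oriented by the parametrizations $y\mapsto(y,\pm1)/|(y,\pm1)|$, $y\in\R^n$. Then $D^+-D^-$ is a fundamental cycle and $\tau D^\pm=(-1)^nD^\mp$. The complex
\[
N=\{x\in C(S)\mid\tau x=(-1)^nx,\ \epsilon x=0\}
\]
is acyclic, and it contains $D^++D^-$ and the equator $f(\lambda)$. By symmetry and degree,
\begin{equation}\label{equ:inN}
F(\lambda)\ \text{ and all }\ (\pi_{ij})_*F(\mu)\ \text{ lie in }\K[t,dt]\otimes N.
\end{equation}
By averaging, choose a linear form $\omega$ on $C_n(S)$ with $\omega(D^+-D^-)=1$ and $\omega\tau=(-1)^{n+1}\omega$. Extend $\omega\otimes\omega$ to a linear form $\Theta$ on $C_{2n}(S\times S)$, and let both forms vanish in the other degrees. Then
\[
\omega(N)=0,\qquad\omega(D^\pm)=\pm\tfrac12,
\]
and $\Theta$ vanishes on boundaries, as there are no chains of degree $2n+1$. Finally, define $\theta=\Theta\circ(\pi_{13},\pi_{23})_*$ on $E_{n+1}(3)$.

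\subsection{The obstruction}
We compute $\theta(h(\mu))$ in two ways.

\begin{lemma}\label{lem:four}
$\theta(h(\mu))=0$.
\end{lemma}
\begin{proof}
Apply $\Theta\circ(\pi_{ac},\pi_{bd})_*$ to \eqref{equ:homotopy} with $x=g$. The first term gives zero. So does $f(g)$, which maps into $S^{n-1}\times S^{n-1}$. We go through the contributions of the terms \eqref{equ:faces} to $h(\partial g)$.

If $A$ is $\{a,c\}$, $\{b,d\}$ or a triple, then one of $\pi_{ac},\pi_{bd}$ depends only on the inner configuration and the other only on the outer one. The image is thus a cross product. In each case one factor is listed in \eqref{equ:inN}, so the contribution is zero.

For the remaining pairs both directions depend only on the outer configuration, and the inner chain enters through its augmentation. For $\{a,b\}$, $\{a,d\}$ and $\{b,c\}$ this is $\epsilon F(\lambda)=0$. For $\{c,d\}$ it is $\epsilon F(\wedge)$, a closed element of $\Omega_2$ of degree zero, hence the constant $1$. This last term contributes $\pm\theta(h(\mu))$.
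\end{proof}

\begin{lemma}\label{lem:three}
$\theta(h(\mu))=\pm\frac1{12}$.
\end{lemma}
\begin{proof}
Let $M\subset E_{n+1}(3)$ be spanned by the composites of two elements of $N$, on all three boundary faces. These faces are disjoint, so $M\cong(N\otimes N)^{\oplus3}$ is acyclic. As in the previous proof, $\theta(M)=0$. By \eqref{equ:homotopy} and \eqref{equ:inN}, $\partial h(\mu)\equiv f(\mu)$ modulo $M$.

We construct a second chain with this property. For $\sigma\in\bbS_3$ let $J_\sigma\subset\FM_{n+1}(3)$ be the closure of the set of configurations
\[
\bigl((x_1,\sigma(1)),\ (x_2,\sigma(2)),\ (x_3,\sigma(3))\bigr),\qquad x\in(\R^n)^3/\R^n.
\]
Orient all $J_\sigma$ by one fixed orientation of $(\R^n)^3/\R^n$. There are four boundary faces. On one of them all $x_i$ are far apart, the heights become negligible, and we obtain $\FM_n(3)$. On each of the others, one difference $x_i-x_j$ stays finite while the third point goes to infinity. There the outer direction runs over the equator, and the inner direction over $D^+$ or $D^-$ according to the sign of $\sigma(i)-\sigma(j)$. For a suitable choice of the orientation we get
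\[
\partial J_\sigma=f(\mu)+\sum_{i<j}\pm\, f(\lambda)\circ_{\{i,j\}} D^{\operatorname{sign}(\sigma(i)-\sigma(j))},
\]
with signs $\pm$ independent of $\sigma$. Since $D^++D^-\in N$, the average $J=\frac16\sum_\sigma J_\sigma$ satisfies $\partial J\equiv f(\mu)$ modulo $M$.

Thus $J-h(\mu)$ is a cycle in $E_{n+1}(3)/M$, on which every transposition acts by $(-1)^n$. The homology of this complex in degree $2n$ is the weight two part of $\e_{n+1}(3)$, which is the irreducible two-dimensional representation of $\bbS_3$. So the cycle is a boundary, and $\theta(h(\mu))=\theta(J)$.

Let $s_i$ be the sign of $\sigma(i)-\sigma(3)$. Up to a sign independent of $\sigma$, the map $(\pi_{13},\pi_{23})$ takes $J_\sigma$ to $D^{s_1}\times D^{s_2}$. We have $s_1=s_2$ for four of the six permutations. Hence $\theta(J)=\pm\frac16\cdot\frac14\,(4-2)=\pm\frac1{12}$.
\end{proof}

Lemmas \ref{lem:four} and \ref{lem:three} contradict each other. So $\iota$ is not formal in arities $\leq4$, and Theorem \ref{thm:main} is proved.
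\hfill\qed

\section{Shuffle version of the results}
In this section we prove Theorem \ref{thm:shuffle}. Let $p<\infty$ and $n\geq2$.

\subsection{The formal range}\label{ss:range}
We adapt the weight argument of \cite{Pet,CH,BH}. We may take $\K=\F_p$. Put $r=(n-1)(p-1)+2$, and let $\op M$ be a minimal model of the truncated shuffle operad $E_n$. It is finite-dimensional. Let $u$ generate $\F_p^\times$. The homotopy automorphism in (B) is represented by a quasi-isomorphism $\varphi\colon\op M\to\op M$. By minimality $\varphi$ is invertible, and so it has finite order. Passing to a $p^a$-th power does not change the action on homology, so we may assume that the order is prime to $p$.

The eigenspaces $\op M_w=\ker(\varphi-u^w)$ are then direct summands, and composition adds their indices. The homology of $\op M_w$ lies in degrees congruent to $w(n-1)$ modulo $(n-1)(p-1)$.

The underlying shuffle operad of $\hoe_n$ is quasi-free on the same generators \cite{DK}. We construct a map $\hoe_n\to\op M$ sending weight $w$ into $\op M_w$, by induction on the arity $j$. For $j=2$ we choose representing cycles. For $j=3$ the obstructions vanish because the relations of $\e_n$ hold in $H(\op M)$. For $4\leq j\leq r$, the obstruction for a generator of weight $w$ lies in $H(\op M_w)$ in degree $w(n-1)+j-3$, by \eqref{equ:degrees}. This group is zero, since $0<j-3<(n-1)(p-1)$. The resulting map is a quasi-isomorphism.

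\subsection{The obstruction}
Put $r=n(p-1)+2$, and suppose that the shuffle operad $E_n$ is formal in arities $\leq r$. We will recover enough of the action of $\bbS_p$ to contradict Lemma \ref{lem:dold}.

Let $\op T$ be the poset of rooted trees with leaves $1,\dots,r$ whose vertices have at least two inputs, with edge contractions as arrows. Such a tree is the same as a family of proper subsets of $\{1,\dots,r\}$ of size at least two, any two of which are nested or disjoint. A shuffle operad $\op P$ defines a diagram $T\mapsto\op P(T)=\bigotimes_{v\in T}\op P(|v|)$ on $\op T$, the inputs of a vertex being ordered by their least leaves. This construction preserves quasi-isomorphisms. The diagram of $\Com\subset\e_n$ is the constant diagram $\K$. If $B$ is a cofibrant replacement of it, formality therefore gives a natural transformation $B(T)\to E_n(T)$ which is an isomorphism on $H_0$.

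Let $\op H$ be the poset of tuples $(A_1,\dots,A_p)$ of disjoint nonempty subsets of $\{1,\dots,r\}$, ordered by componentwise inclusion. It is the face poset of the $p$-fold deleted product of the $(r-1)$-simplex. By \cite{BSS} this space is $(r-1-p)$-connected, and
\[
r-1-p=(n-1)(p-1).
\]
Let $\op S$ be the poset of nonempty chains $c=(A^0<\dots<A^s)$ in $\op H$, with an arrow from each chain to its subchains. The sets $A_i^j$ with at least two elements form a tree $T(c)$. This defines a functor $\op S\to\op T$, which is invariant under the action of $\bbS_p$ on the index $i$.

Given $c$, choose $a_i\in A^s_i$ for each $i$. Composing along $T(c)$ and forgetting all points except $a_1,\dots,a_p$ defines a chain map
\[
E_n(T(c))\to E_n(r)\to E_n(p).
\]
It does not depend on the choices, because the points of $A_i^s$ form a cluster on the stratum of $T(c)$. For a subchain we may choose the $a_i$ in its largest member, so these maps are compatible with the arrows of $\op S$. They are also $\bbS_p$-equivariant. Using the bar construction for the homotopy colimit, we obtain an equivariant map
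\[
\operatorname*{hocolim}_{c\in\op S}B(T(c))\longrightarrow E_n(p)
\]
which is an isomorphism on $H_0$. Its source has the homology of $\op H$. This contradicts Lemma \ref{lem:dold}. The last assertion of Theorem \ref{thm:shuffle} follows, since the target of a formal map is formal.
\hfill\qed

\section{Planar version of the results}
We prove Theorem \ref{thm:planar}. Formality in arities $\leq p+1$ follows from Section \ref{ss:range}. Suppose that $E_2$ is formal as a planar operad in arities $\leq r=p+2$.

\subsection{Reduction to an operad of tori}
The tori $(S^1)^{\binom j2}$ form a planar operad, the choose-two operad of \cite{Sin}. The coordinate $(a,b)$ of a composite is taken from the inner factor if $a$ and $b$ both belong to it, and from the outer factor otherwise. The maps $(\pi_{ab})_{a<b}$ define a map from $\FM_2$ to this operad, which is a homeomorphism in arity two. The construction is functorial in the space $S^1$, which we replace by the nerve of $\Z$.

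So let $L_j=\Z^{\binom j2}$, and let $\op B(j)$ be the normalized bar complex of the group $L_j$ over $\K$. We obtain a morphism $E_2\to\op B$ in the homotopy category of planar operads, which is an isomorphism on homology in arity two. The canonical generator $m$ of $\op B(2)_0$ is associative. Its Hochschild differential $\delta$ comes from a cosimplicial structure on $L_\bullet$, whose codegeneracies forget a point. The normalization of $L_\bullet$ is $\Z$, placed in degree $2$.

\begin{lemma}\label{lem:zigzag}
There are chains $b_j\in\op B(j)$ of degree $j-1$, for $2\leq j\leq p+2$, such that $b_2$ represents a nonzero class in $H_1(\Z;\K)$ and $\partial b_j=\pm\delta b_{j-1}$ for $3\leq j\leq p+2$.
\end{lemma}
\begin{proof}
Let $R=\K[\eta]/(\eta^2)$, with $\eta$ of degree $-1$. The bracket is a Hochschild cocycle, so $\wedge+\eta\,[\,,]$ is an associative operation in $R\otimes\e_2$. The planar operad $A_\infty$ is cofibrant, and $R\otimes-$ preserves quasi-isomorphisms. By formality we thus get an $A_\infty$-structure
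\[
m_j+\eta\, b_j\in R\otimes\op B(j),\qquad 2\leq j\leq p+2,
\]
in which $m_2$ and $b_2$ are nonzero in homology. After rescaling, $m_2=m$. It is enough to arrange that $m_j=0$ for $3\leq j\leq p+1$, since the coefficients of $\eta$ in the $A_\infty$-relations are then the stated equations.

We have $H_w(\op B(\bullet))=\Lambda^w(L_\bullet\otimes\K)$. For $w<p$ this is the sign summand of $(L_\bullet\otimes\K)^{\otimes w}$. By the Eilenberg--Zilber theorem, the cohomology of this tensor power is a trivial representation of $\bbS_w$, placed in degree $2w$. So $(H_w(\op B(\bullet)),\delta)$ is acyclic for $2\leq w<p$, and for $w=1$ its cohomology lies in arity two. In particular,
\begin{equation}\label{equ:exact}
(H_{j-2}(\op B(\bullet)),\delta)\text{ is exact in arity }j\text{ for }3\leq j\leq p+1.
\end{equation}

We now use Kadeishvili's inductive argument. Given $\nu\in\op B(i)$ of degree $i-1$, with $i\geq2$, we may transport our structure along the $A_\infty$-isomorphism with components $\id$ and $\nu$. The formulas use only planar compositions and have integer coefficients. This leaves $m_2$, $b_2$ and all operations of arity $<i$ unchanged, and it adds $\pm\partial\nu$ to $m_i$. If $\partial\nu=0$, it adds $\pm\delta\nu$ to $m_{i+1}$.

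Suppose that $3\leq j\leq p+1$ and that $m_i=0$ for $3\leq i<j$. The relations of arities $j$ and $j+1$ show that $m_j$ is a cycle and that $\delta[m_j]=0$. By \eqref{equ:exact}, $m_j=\delta\nu+\partial\nu'$ with $\partial\nu=0$. Transporting along $\pm\nu$ and then along $\pm\nu'$ makes $m_j$ zero.
\end{proof}

\subsection{The obstruction}
We show that the chains of Lemma \ref{lem:zigzag} cannot exist. This is an explicit instance, with control on the arity, of Goodwillie's vanishing theorem for classes of negative total degree \cite{Goo}. For $p=2$, the equation for $b_4$ is the one on which Salvatore \cite{Sal} found his obstruction.

Let $K_{j,q}\subset\Sym^p\Hom(L_j^{\,q},\K)$ be the space of homogeneous polynomials of degree $p$ in $q$ arguments from $L_j$, all of whose monomials involve every argument. Evaluation takes $K_{j,q}$ to normalized $q$-cochains of $L_j$. The transposes of $\partial$ and $\delta$ are defined on polynomials, and give commuting differentials
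\[
\partial^*\colon K_{j,q}\to K_{j,q+1},\qquad\delta^*\colon K_{j+1,q}\to K_{j,q}.
\]
We need two facts.
\begin{itemize}
\item $K_{j,q}=0$ for $q>p$. This is clear from the definition.
\item The complex $(K_{\bullet,q},\delta^*)$ is exact in degrees $j<2p$. Indeed, it is a direct summand of $\Sym^p$ of a simplicial vector space whose normalization is $\K^q$ in degree $2$. By the d\'ecalage isomorphisms \cite[I.4.3.2]{Ill}, the homology of this symmetric power is the divided power $\Gamma^p(\K^q)$, concentrated in degree $2p$.
\end{itemize}

Let $x$ be the coordinate on $L_2=\Z$, and put $y_2=x^p\in K_{2,1}$. This polynomial is additive, so $\partial^*y_2=0$. Also $\delta^*y_2=0$, because $L_1=0$. Choose $y_3\in K_{3,1}$ with $\delta^*y_3=y_2$. Since $p+1<2p$, we can continue and choose $y_j\in K_{j,j-2}$ with
\[
\delta^*y_{j+1}=\partial^*y_j\qquad(3\leq j\leq p+1).
\]
At each step the right hand side is a $\delta^*$-cycle by the preceding equation. The last element satisfies $\partial^*y_{p+2}\in K_{p+2,p+1}=0$. Pairing with the chains of Lemma \ref{lem:zigzag} gives
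\[
\langle y_2,b_2\rangle=\langle y_3,\delta b_2\rangle=\pm\langle\partial^*y_3,b_3\rangle=\pm\langle y_4,\delta b_3\rangle=\dots=\pm\langle\partial^*y_{p+2},b_{p+2}\rangle=0.
\]
But $a^p=a$ in $\K$ for every integer $a$. So the cochain defined by $y_2$ generates $H^1(\Z;\K)$, and $\langle y_2,b_2\rangle\neq0$. This contradiction proves Theorem \ref{thm:planar}.
\hfill\qed

\begin{rem}
The codimension one obstruction, in contrast, disappears in the planar setting when $n\geq2$. There is a planar morphism $s\colon\Com\to E_1$ in the homotopy category, given by the increasing configurations. So \eqref{equ:factor} holds for planar operads with $k=1$. For $r<p$, Section \ref{sec:k2} identifies $\iota'\colon E_1\to E_{n+1}$ with a map that factors through $\Com\subset\e_{n+1}$. As in Lemma \ref{lem:criterion}, it follows that $E_n\to E_{n+1}$ is formal in arities $\leq r$ as a map of planar operads.
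\end{rem}

\begin{thebibliography}{99}

\bibitem{BSS} I. B\'ar\'any, S. B. Shlosman, and A. Sz\H{u}cs.
On a topological generalization of a theorem of Tverberg.
\emph{J. London Math. Soc.} 23 (1981), 158--164.

\bibitem{BZ} P. Blagojevi\'c and G. Ziegler.
Convex equipartitions via equivariant obstruction theory.
\emph{Israel J. Math.} 200 (2014), 49--77.

\bibitem{BCH} P. Boavida de Brito, J. Cirici, and G. Horel.
Equivariant formality of the little disks operad.
arXiv:2501.03726.

\bibitem{BH} P. Boavida de Brito and G. Horel.
On the formality of the little disks operad in positive characteristic.
\emph{J. London Math. Soc.} 104 (2021). arXiv:1903.09191.

\bibitem{Bud} R. Budney.
An operad for splicing.
\emph{J. Topol.} 5 (2012), 945--976.

\bibitem{CH} J. Cirici and G. Horel.
\'Etale cohomology, purity and formality with torsion coefficients.
\emph{J. Topol.} 15 (2022), 2270--2297.

\bibitem{Dold} A. Dold.
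Simple proofs of some Borsuk--Ulam results.
\emph{Contemp. Math.} 19 (1983), 65--69.

\bibitem{DK} V. Dotsenko and A. Khoroshkin.
Gr\"obner bases for operads.
\emph{Duke Math. J.} 153 (2010), 363--396.

\bibitem{Fr} B. Fresse.
Koszul duality of $E_n$-operads.
\emph{Selecta Math.} 17 (2011), 363--434.

\bibitem{FW} B. Fresse and T. Willwacher.
The intrinsic formality of $E_n$-operads.
\emph{J. Eur. Math. Soc.} 22 (2020). arXiv:1503.08699.

\bibitem{Goo} T. Goodwillie.
A remark on the homology of cosimplicial spaces.
\emph{J. Pure Appl. Algebra} 127 (1998), 167--175.

\bibitem{HLTV} R. Hardt, P. Lambrechts, V. Turchin, and I. Voli\'c.
Real homotopy theory of semi-algebraic sets.
\emph{Algebr. Geom. Topol.} 11 (2011), 2477--2545.

\bibitem{Hin} V. Hinich.
Homological algebra of homotopy algebras.
\emph{Comm. Algebra} 25 (1997), 3291--3323.

\bibitem{Ill} L. Illusie.
\emph{Complexe cotangent et d\'eformations I}.
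Lecture Notes in Math. 239, Springer, 1971.

\bibitem{K} M. Kontsevich.
Operads and motives in deformation quantization.
\emph{Lett. Math. Phys.} 48 (1999), 35--72.

\bibitem{LV} P. Lambrechts and I. Voli\'c.
Formality of the little $N$-disks operad.
\emph{Mem. Amer. Math. Soc.} 230 (2014), no. 1079.

\bibitem{Lod} J.-L. Loday.
\emph{Cyclic Homology}.
Grundlehren Math. Wiss. 301, Springer, 1992.

\bibitem{MS} A. Marino and P. Salvatore.
Non collapse of the Sinha spectral sequence for knots in $\R^3$.
arXiv:2504.16785.

\bibitem{Mor} S. Moriya.
Sinha's spectral sequence for long knots in codimension one and non-formality of the little 2-disks operad.
arXiv:2303.08111.

\bibitem{Pet} D. Petersen.
Minimal models, GT-action and formality of the little disk operad.
\emph{Selecta Math.} 20 (2014). arXiv:1303.1448.

\bibitem{Sal} P. Salvatore.
Planar non-formality of the little discs operad in characteristic two.
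\emph{Q. J. Math.} 70 (2019). arXiv:1807.11671.

\bibitem{Sin} D. Sinha.
Operads and knot spaces.
\emph{J. Amer. Math. Soc.} 19 (2006), 461--486.

\bibitem{TW} V. Turchin and T. Willwacher.
Relative (non-)formality of the little cubes operads and the algebraic Cerf lemma.
\emph{Amer. J. Math.} 140 (2018), 277--316.

\end{thebibliography}
\end{document}
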